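\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ka}{K^{\mathrm a}}
\newcommand{\Kb}{K'^{\,\mathrm a}}
\newcommand{\tG}{\widetilde{\Gamma}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
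\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Real algebraicity of invariant measures]{Real algebraicity of invariant measures for groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex algebraic variety of dimension $n$, and let $\Gamma$ be a group of birational transformations of $X$ containing a non-constant translation along a family of abelian varieties. Assume that no equivariant finite cover of $X$ has an invariant fibration or is birational to an abelian variety. We classify the ergodic $\Gamma$-invariant probability measures that do not charge proper subvarieties: they have a real analytic density, either on $X$ or on a totally real algebraic subvariety of dimension $n$. This extends the classification of Cantat and Dujardin from automorphisms of surfaces to birational transformations in any dimension, and shows that the supports are semi-algebraic.
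\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background, aims and plan of the article}\label{ss:background}
Let $X\subset(\PP^1_\CC)^{n+1}$ be a smooth hypersurface of multidegree $(2,\ldots,2)$. Forgetting the $i$-th coordinate gives a map of degree two onto $(\PP^1_\CC)^n$, and exchanging its sheets gives a birational involution $\iota_i$ of $X$. The group generated by $\iota_0,\ldots,\iota_n$ preserves a holomorphic $n$-form $\eta$ up to sign, so it preserves the measure $|\eta|^2$ on $X(\CC)$. If the equation of $X$ is real, the group also preserves the measure $|\eta|$ on $X(\R)$. One would like to know whether there are other invariant measures, apart from those living on proper subvarieties.

\subsubsection{Automorphisms of surfaces}
After earlier work of Cantat on K3 surfaces \cite{Can01}, Cantat and Dujardin studied this question for non-elementary groups of automorphisms of a projective surface that contain a parabolic element. By \cite[Theorem A]{CD21}, an ergodic invariant measure that charges no proper subvariety is absolutely continuous, either on the surface or on a totally real analytic surface $\Sigma$ in a Zariski open subset. They also prove that the closure of $\Sigma$ is semi-analytic under an additional assumption, and that $\Sigma$ need not be fixed by an antiholomorphic involution. Their proofs involve the analytic continuation of germs of $\Sigma$ and Kodaira's description of singular fibres. In \cite[\S 1.2]{CD23} they single out, as an important challenge, the extension of their results to birational transformations or to higher dimensions.

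\subsubsection{Varieties of arbitrary dimension}
Amerik and Verbitsky \cite{AV23} showed that a parabolic automorphism of a hyperk\"ahler manifold preserving a Lagrangian fibration has dense orbits in almost every fibre, and deduced ergodicity results for the volume; see also \cite{AC25}. A singular invariant measure, however, may live entirely on the fibres where orbits are not dense.

The aim of this article is to classify invariant measures for groups of birational transformations in any dimension. The transcendence results we need are proved in \S\ref{sec:points}. We treat real varieties in \S\ref{sec:real}, and we deduce the complex case and some applications in \S\ref{sec:complex}.

\subsection{Summary of the main results}\label{ss:summary}
Let $V$ be a geometrically irreducible variety over $\R$ or $\CC$. Let $K=\CC(V)$, and fix an algebraic closure $\Ka$ of $K$.

A point $s$ of an abelian variety $A$ over an algebraically closed field $\Omega\supset\CC$ is \emph{constant} if a non-zero multiple of $s$ lies in $\phi(A_0(\CC))$, for some complex abelian variety $A_0$ and some homomorphism $\phi\colon A_{0,\Omega}\to A$. In particular, torsion points are constant.

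\begin{definition}\label{def:twist}
An element $g\in\Bir(V)$ is a \emph{twist} if there exist, over the ground field, a smooth birational model $V_g$ of $V$, a dominant morphism $\pi\colon V_g\to B$, an abelian scheme $A\to B$ acting freely on $V_g$ over $B$, and a section $s\in A(B)$, such that
\[
g(x)=x+s(\pi(x))
\]
and the value of $s$ at the geometric generic point of $B$ is not constant.
\end{definition}

If $s$ is constant, then after a finite base change a power of $g$ belongs to an algebraic group action, so the iterates of $g$ have bounded degree. Therefore every fibrewise translation whose iterates have unbounded degree is a twist. This applies to Halphen twists of surfaces, and to suitable powers of the parabolic automorphisms studied in \cite{AV23}.

Given a subgroup $\Gamma\subset\Bir(V)$, let $\tG$ be the group of automorphisms of $\Ka$ that extend the action on $K$ of an element of $\Gamma$. A subgroup of $\tG$ is \emph{large} if it has finite index and contains an open subgroup of $\Gal(\Ka/K)$. A \emph{cover} is a finite extension of $K$ in $\Ka$ that is stable under a large subgroup.

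\begin{definition}\leavevmode
\begin{enumerate}
\item The group $\Gamma$ is \emph{strongly primitive} if no large subgroup of $\tG$ stabilizes an algebraically closed field $L$ with $\CC\subsetneq L\subsetneq\Ka$.
\item The group $\Gamma$ is \emph{of Kummer type} if some cover is the function field of an abelian variety.
\end{enumerate}
\end{definition}

In geometric terms, condition (1) says that no invariant fibration appears after passing to a subgroup of finite index and to an equivariant generically finite cover.

A measure on the real (resp.\ complex) points of a real (resp.\ complex) variety is \emph{diffuse} if it gives no mass to proper real (resp.\ complex) subvarieties. Birational transformations act on diffuse measures. For a complex variety $X$, we view $X(\CC)$ as the set of real points of the Weil restriction $\Res_{\CC/\R}X$.

\begin{theorem}\label{thm:complex}
Let $X$ be an irreducible complex variety of dimension $n$. Let $\Gamma\subset\Bir(X)$ be a strongly primitive group that contains a twist and is not of Kummer type. Every ergodic, diffuse, $\Gamma$-invariant probability measure $\mu$ on $X(\CC)$ satisfies one of the following assertions.
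\begin{enumerate}
\item The measure $\mu$ has a positive real analytic density on a dense Zariski open subset of $X$. There is at most one measure of this kind.
\item There are geometrically irreducible real subvarieties $W_1,\ldots,W_r\subset\Res_{\CC/\R}X$ of dimension $n$, permuted by $\Gamma$, such that the projections $W_{i,\CC}\to X$ are dominant. There are dense smooth open subsets $U_i\subset W_i$ such that $\mu$ is carried by a union of connected components of the manifolds $U_i(\R)$, and has a positive real analytic density on each of these components.
\end{enumerate}
In particular, the support of $\mu$ is semi-algebraic.
\end{theorem}

In case (2), the set $W_i(\R)$ is a totally real submanifold of $X(\CC)$ wherever $X$ is smooth and $W_{i,\CC}\to X$ is \'etale. For real varieties there is a single case.

\begin{theorem}\label{thm:real}
Let $V$ be a geometrically irreducible real variety. Let $\Gamma\subset\Bir(V)$ be a strongly primitive group that contains a twist and is not of Kummer type. There is a dense smooth open subset $U\subset V$ with the following property. On each connected component of $U(\R)$, every diffuse $\Gamma$-invariant probability measure either vanishes or has a positive real analytic density, and this density is unique up to a scalar.
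\end{theorem}

\begin{remark}\label{rem:main}\leavevmode
\begin{enumerate}
\item On a surface, a group containing an element of dynamical degree greater than one is strongly primitive. Indeed, dynamical degrees do not change on covers, and a birational map of a surface that preserves a fibration has dynamical degree one. Hence Theorem \ref{thm:complex} applies to the groups of \cite{CD21} that are not of Kummer type. It shows that the totally real surfaces carrying their invariant measures are semi-algebraic.
\item Groups of Kummer type must be excluded. Let $E$ be an elliptic curve that is not isogenous to its complex conjugate, and let $c\subset E(\CC)$ be a circle subgroup. By Sheth and Tamiozzo \cite[\S 2]{ST25}, the circle $c$ is Zariski dense in $\Res_{\CC/\R}E$. The Haar measure of $c\times c$ is diffuse on $E\times E$, and it is invariant and ergodic under $\mathrm{SL}_2(\Z)$. It satisfies neither (1) nor (2).
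\item We do not treat groups without twists, or measures carried by proper complex subvarieties. For automorphisms of surfaces, it is shown in \cite{CD21} that there are finitely many measures of type (2) outside the Kummer case. In general, we only obtain finiteness once the varieties $W_i$ are fixed.
\end{enumerate}
\end{remark}

\subsubsection{Varieties with trivial canonical bundle}
For these varieties the hypotheses can be checked on the space $N^1(X)$ of real divisor classes. The group $\Bir(X)$ acts on this space, because its elements are isomorphisms in codimension one.

\begin{corollary}\label{cor:cy}
Let $X$ be a simply connected projective manifold with trivial canonical bundle and irreducible holonomy, that is, a Calabi--Yau or hyperk\"ahler manifold. Let $\Gamma\subset\Bir(X)$ contain a twist, and assume that no non-zero class in $N^1(X)$ has a finite orbit. Then Theorem \ref{thm:complex} applies. The measure in case (1) is the canonical volume, and in case (2) the maps $W_{i,\CC}\to X$ are birational.
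\end{corollary}

The next statement answers the question of \S\ref{ss:background} for general hypersurfaces.

\begin{corollary}\label{cor:wehler}
Let $n\geq3$, and let $X\subset(\PP^1_\CC)^{n+1}$ be a smooth hypersurface of multidegree $(2,\ldots,2)$ whose projections to $(\PP^1_\CC)^n$ contract no divisor. Let $\mu$ be a diffuse probability measure that is invariant and ergodic under $\langle\iota_0,\ldots,\iota_n\rangle$. Then either $\mu$ is a multiple of $|\eta|^2$, or $X$ has a real equation for suitable coordinates on the factors $\PP^1_\CC$, and $\mu$ is a multiple of the restriction of $|\eta|$ to an open semi-algebraic subset of $X(\R)$.
\end{corollary}

\subsubsection{Strategy of the proof}
As in \cite{Can01, CD21}, we start from the fact that a measure invariant under a translation of a compact torus is invariant under the closed subgroup it generates. On a real variety, the fibres where this subgroup is too small lie in countably many analytic sets, given by linear relations between an abelian logarithm and periods. We show that a Zariski dense analytic submanifold of codimension $c$ satisfies such relations for at most $c$ independent twists. This follows from Gao's Ax--Schanuel theorem \cite{Gao20a}; theorems of this type were applied to Betti maps in \cite{ACZ20, Gao20b}. Outside the Kummer case, conjugation produces arbitrarily many independent twists. It follows that an invariant diffuse measure charges no proper analytic subset, so the exceptional fibres can be ignored.

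For a complex variety, we apply this argument to the real Zariski closure of the measure, whose base change lies in the product of $X$ and its conjugate. The same base change is used in \cite{Tam23, ST25} to reduce real transcendence questions on Riemann surfaces to complex ones.

\subsection{Notation and conventions}
\begin{itemize}
\item[-] Subvarieties are closed, and analytic submanifolds are locally closed.
\item[-] An invariant measure is ergodic if every Borel set that is invariant up to null sets has measure zero or one.
\item[-] A twist comes with a choice of data as in Definition \ref{def:twist}. We shrink $B$ freely; in particular, we take it smooth and affine.
\end{itemize}

\section{Points of abelian varieties over function fields}\label{sec:points}

In this section $\Omega$ is an algebraically closed field containing $\CC$. We introduce a notion of independence for points of abelian varieties over $\Omega$, and we bound the number of linear relations between their logarithms and periods.

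\subsection{The subspace attached to a point}
The constant points of an abelian variety form a subgroup. Homomorphisms send constant points to constant points, and a point is constant as soon as its image by an isogeny is.

\subsubsection{}
Choose one abelian variety $E$ in each isogeny class of simple abelian varieties over $\Omega$. The quotient $\cS_E$ of $E(\Omega)$ by the constant points is a vector space over the division algebra $D_E=\End(E)\otimes\Q$. We set
\[
\cS(\Omega)=\bigoplus_E\cS_E .
\]
A \emph{subspace} of $\cS(\Omega)$ is a direct sum $S=\bigoplus S_E$ of $D_E$-subspaces, and its dimension is $\sum_E\dim E\cdot\dim_{D_E}S_E$. The lattice of subspaces does not depend on the chosen representatives, hence the group $\Aut(\Omega/\CC)$ acts on it.

For a point $s$ of an abelian variety $A$ over $\Omega$, we denote by $\langle s\rangle$ the subspace spanned by the images of $s$ under all homomorphisms $A\to E$.

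Homomorphisms of abelian varieties do not change under extension of algebraically closed fields. Therefore, for an algebraically closed field $L$ with $\CC\subset L\subset\Omega$, we may regard $\cS(L)$ as a subspace of $\cS(\Omega)$. Note that $\cS(\CC)=0$.

\begin{lemma}\label{lem:basic}
Let $A$ be an abelian variety over $\Omega$, and let $s\in A(\Omega)$.
\begin{enumerate}
\item There is a unique abelian subvariety $A^\circ\subset A$ such that, for every homomorphism $\phi\colon A\to A_1$, the point $\phi(s)$ is constant if and only if $\phi(A^\circ)=0$. We have $\dim A^\circ=\dim\langle s\rangle$, and the subvariety attached to $\phi(s)$ is $\phi(A^\circ)$.
\item If $(A,s)=\prod_i(A_i,s_i)$ then $\langle s\rangle=\sum_i\langle s_i\rangle$. If this sum is direct, then $A^\circ=\prod_iA_i^\circ$.
\item For algebraically closed subfields $L,L'\subset\Omega$ containing $\CC$, we have $\cS(L)\cap\cS(L')=\cS(L\cap L')$.
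\end{enumerate}
\end{lemma}

\begin{proof}
Up to isogeny $A=\prod E^{r_E}$. After a further isogeny, we may assume that the first $d_E$ coordinates of $s$ in $E^{r_E}$ are $D_E$-linearly independent in $\cS_E$, and that the others are constant. Then $A^\circ=\prod E^{d_E}$ has the required property and the stated dimension. Uniqueness and the last assertion of (1) follow from this property.

The first assertion of (2) holds by definition. By (1) we have $A^\circ\subset\prod A_i^\circ$, and the two sides have the same dimension if the sum is direct.

For (3), let $e\in E(\Omega)$. Choose a polarization and a level structure on $E$. The pair $(E,e)$ gives an $\Omega$-point of the universal abelian scheme over a fine moduli space; let $L_e\subset\Omega$ be the algebraic closure of its residue field. If $E$ is defined over an algebraically closed subfield, so are its polarizations, level structures, isogenies and constant points. Therefore the class of $e$ lies in $\cS(L)$, when it is non-zero, if and only if $L_e\subset L$. This proves (3).
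\end{proof}

In the same way, each isogeny class $E$ has a smallest algebraically closed field of definition containing $\CC$, which we denote by $L_E$.

\subsection{Moving a subspace}
The following is a linear analogue of Neumann's separation lemma \cite{Neu76}; compare also \cite{BL89}.

\begin{lemma}\label{lem:neumann}
Let $\Delta\subset\Aut(\Omega/\CC)$ be a subgroup, and let $S\subset\cS(\Omega)$ be a finite-dimensional subspace. Assume that $S\cap T=0$ for every finite-dimensional $\Delta$-stable subspace $T$. Then, for every $m$, there exist $\theta_1,\ldots,\theta_m\in\Delta$ such that the sum $\sum_i\theta_iS$ is direct.
\end{lemma}

\begin{proof}
For a finite-dimensional subspace $T$, let $d(T)=\min_{\theta\in\Delta}\dim(\theta S\cap T)$. By induction on $m$, it suffices to show that $d(T)$ always vanishes.

Choose $T$ such that $d=d(T)$ is maximal. The intersection $T_\infty$ of all translates of $T$ is $\Delta$-stable, and it equals $\delta_1T\cap\cdots\cap\delta_rT$ for some $\delta_i\in\Delta$. Let $T'=\sum_i\delta_iT$. By maximality, there is $\theta\in\Delta$ with $\dim(\theta S\cap T')\leq d$. Each subspace $\theta S\cap\delta_iT$ has dimension at least $d(\delta_iT)=d$, hence equals $\theta S\cap T'$. Therefore $\theta S\cap T_\infty$ has dimension $d$. As $\theta S\cap T_\infty=\theta(S\cap T_\infty)=0$, we obtain $d=0$.
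\end{proof}

\subsection{A consequence of the Ax--Schanuel theorem}
Let $\mathfrak A$ be the universal family over the moduli space of principally polarized abelian varieties of dimension $h$ with a fixed level structure of level at least three. Let $u\colon\CC^h\times\mathfrak H_h\to\mathfrak A$ be its uniformization, sending $(z,\tau)$ to the class of $z$ in $\CC^h/(\Z^h+\tau\Z^h)$.

An irreducible algebraic subset of $\CC^h\times\mathfrak H_h$ is an analytic component of the trace of an algebraic subvariety of the ambient affine space. It is \emph{bialgebraic} if its image by $u$ is an algebraic subvariety. We write $Z^{\mathrm{Zar}}$ for the smallest algebraic set containing $Z$.

\begin{theorem}[Gao {\cite{Gao20a}, \cite[\S\S 4--5]{Gao20b}}]\label{thm:gao}
Let $Z\subset\CC^h\times\mathfrak H_h$ be a connected complex submanifold. Let $\widetilde Y$ be the smallest bialgebraic subset containing $Z$, and let $Y=u(\widetilde Y)$.
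\begin{enumerate}
\item We have $\dim Z^{\mathrm{Zar}}+\dim u(Z)^{\mathrm{Zar}}\geq\dim Z+\dim Y$.
\item Let $Q$ be the image of $Y$ in the moduli space. There is a finite surjective map $Q'\to Q$ such that $Y$ is the image of a translate of an abelian subscheme of $\mathfrak A_{Q'}$ by the sum of a torsion section and of a constant section of a constant abelian subscheme.
\end{enumerate}
\end{theorem}

\subsubsection{Period forms}\label{sss:periodforms}
Let $V$ be a smooth irreducible complex variety, let $A\to V$ be an abelian scheme of relative dimension $h$, and let $s\in A(V)$. By uniqueness, the subvariety $A^\circ$ of the geometric generic fibre is defined over $\CC(V)$. We shrink $V$ so that it extends to an abelian subscheme.

Over a small ball $D\subset V(\CC)$, choose a holomorphic section $\lambda$ of $\Lie A$ with $\exp\lambda=s$. A \emph{period} is a holomorphic section of $\Lie A$ over $D$ lying in the kernel of $\exp$. A \emph{period form} is a holomorphic family $\ell$ of linear forms on $\Lie A$ that takes constant values on some frame of $\Lie A$ consisting of periods.

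\begin{proposition}\label{prop:as}
Let $M\subset D$ be a connected complex submanifold that is Zariski dense in $V$. Let $\ell_1,\ldots,\ell_m$ be period forms whose restrictions to $\Lie A^\circ_x$ are linearly independent for every $x\in M$. If the functions $\ell_i(\lambda)$ are constant on $M$, then
\[
m\leq\dim V-\dim M.
\]
\end{proposition}

\begin{proof}
Every non-empty open subset of $M$ is Zariski dense. We may therefore shrink $V$ and $M$, pass to a finite \'etale cover, and replace $A$ by an isogenous abelian scheme. In this way we may assume that $(A,s)$ is given by a morphism $\varphi\colon V\to\mathfrak A$ whose non-empty fibres have the same pure dimension.

Lift $\varphi$ to a map $(z,\tau)\colon D\to\CC^h\times\mathfrak H_h$, where $z$ is the vector of coordinates of $\lambda$. After shrinking $M$, its image is a connected submanifold $Z$. The set $u(Z)$ is Zariski dense in $\varphi(V)$, hence
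\begin{equation}\label{eq:codim}
\dim u(Z)^{\mathrm{Zar}}-\dim Z\leq\dim V-\dim M .
\end{equation}

Let $\widetilde Y$, $Y$ and $Q$ be as in Theorem \ref{thm:gao}; note that $\varphi(V)\subset Y$. Consider the fibre of $Y\to Q$ through the image of the geometric generic point of $V$. By Theorem \ref{thm:gao}(2), each component of this fibre containing $s$ is a translate of an abelian subvariety $H$ of dimension $\dim Y-\dim Q$, and $s$ is constant modulo $H$. Lemma \ref{lem:basic}(1) gives $A^\circ\subset H$. Therefore, for general $x\in M$, the fibre of $\widetilde Y$ over $\tau(x)$ is contained, near $z(x)$, in finitely many affine spaces of dimension $\dim Y-\dim Q$ whose directions contain $\Lie A^\circ_x$.

Periods are of the form $a+\tau b$ with $a,b\in\Z^h$. Hence the coefficients of $\ell_i$ in the coordinates $z$ are rational functions of $\tau$, regular on $\tau(D)$. The relations $\ell_i(z)=\text{constant}$ hold on $Z$, so they hold on $Z^{\mathrm{Zar}}\subset\widetilde Y$. They are independent on each of the above affine spaces. Thus the fibre of $Z^{\mathrm{Zar}}$ over $\tau(x)$ has dimension at most $\dim Y-\dim Q-m$ at $z(x)$, and
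\[
\dim Z^{\mathrm{Zar}}\leq\dim Y-m .
\]
Theorem \ref{thm:gao}(1) yields $m\leq\dim u(Z)^{\mathrm{Zar}}-\dim Z$, and we conclude by \eqref{eq:codim}.
\end{proof}

\section{Invariant measures on real varieties}\label{sec:real}

In this section we establish a criterion for the regularity of invariant measures, and we deduce Theorem \ref{thm:real} from it.

\subsection{Setting and statement of the criterion}\label{ss:setting}
Let $V$ be a geometrically irreducible variety over $\R$ or $\CC$, and let $\Gamma\subset\Bir(V)$. We keep the notation $K$, $\Ka$ and $\tG$ of \S\ref{ss:summary}.

\subsubsection{The objects attached to a twist}
Let $g$ be a twist, with data $(\pi,A,s)$. Via $\pi$, the section $s$ gives a point of an abelian variety over $\Ka$. We denote the associated subspace by $\langle g\rangle\subset\cS(\Ka)$. It is non-zero, and it does not change if $g$ is replaced by a positive power. For $\gamma\in\Gamma$, the map $\gamma^{-1}g\gamma$ is a twist with data $(\pi\circ\gamma,A,s)$. Hence, if $\theta\in\tG$ extends $\gamma^*$, we have
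\begin{equation}\label{eq:conj}
\langle\gamma^{-1}g\gamma\rangle=\theta\langle g\rangle .
\end{equation}

By uniqueness, $A^\circ$ descends to the function field of $B$ over the ground field. We may assume that it extends to an abelian subscheme of $A$. The algebraic sections of $\Lie A^\circ$ over $B$ induce vector fields on $V_g$, which we call the \emph{vector fields of} $g$.

\subsubsection{Two conditions}\label{sss:conditions}
Given twists $g_1,\ldots,g_k\in\Gamma$, consider the following conditions.
\begin{enumerate}
\item[(a)] The vector fields of $g_1,\ldots,g_k$ and their iterated brackets span the tangent space at every point of a dense open subset $U\subset V$, which is identified with an open subset of each $V_{g_j}$.
\item[(b)] The subspace $S=\sum_j\langle g_j\rangle$ has zero intersection with every finite-dimensional $\tG$-stable subspace of $\cS(\Ka)$.
\end{enumerate}

\begin{theorem}\label{thm:criterion}
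Assume that $V$ is real and that $g_1,\ldots,g_k$ satisfy \textup{(a)} and \textup{(b)}. Then the conclusion of Theorem \ref{thm:real} holds for the open set $U$ of \textup{(a)}.
\end{theorem}

\subsection{Degenerate fibres}\label{ss:degenerate}
Let $V$ be real, and let $g$ be a twist. The group of components of $A_b(\R)$ is killed by two. Replacing $g$ by its square, we may assume that $s(b)$ lies in the compact torus $A_b(\R)^0$ for every $b\in B(\R)$. We say that $g$ is \emph{degenerate} at $x\in V_g(\R)$ if, for $b=\pi(x)$, the closure of $\Z s(b)$ does not contain $A_b^\circ(\R)^0$.

\begin{lemma}\label{lem:degenerate}
The following assertions hold.
\begin{enumerate}
\item Locally on $V_g(\R)$, the set where $g$ is degenerate is a countable union of sets of the form $\{\ell(\lambda)=\text{constant}\}$. Here $\lambda$ is a logarithm of $s$, and $\ell$ is a period form that is non-zero on $\Lie A^\circ$ at every real point.
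\item Let $\mu$ be a $g$-invariant probability measure on $V_g(\R)$. Its restriction to the set where $g$ is not degenerate is invariant under the flow of every vector field of $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally on $B(\R)$, choose a real logarithm $\lambda$ of $s$ and a basis $\omega_1,\ldots,\omega_h$ of the lattice of the torus $A_b(\R)^0$. These sections extend holomorphically to a complex neighbourhood, where the $\omega_i$ form a frame of $\Lie A$ consisting of periods. The characters of $A_b(\R)^0$ are given by the linear forms $\ell$ with $\ell(\omega_i)\in\Z$. The condition that such a character be trivial on $A_b^\circ(\R)^0$ is locally constant in $b$. By duality, $g$ is degenerate over $b$ if and only if some character is trivial on $s(b)$ and non-trivial on $A_b^\circ(\R)^0$. The first condition reads $\ell(\lambda)\in\Z$. This proves (1).

For (2), disintegrate $\mu$ along $\pi$. For almost every $b$, the conditional measure is invariant under translation by $s(b)$, hence under the closure of $\Z s(b)$. The flow of a vector field of $g$ acts on each fibre by translations by elements of $A_b^\circ(\R)^0$, and the assertion follows.
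\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
We replace each $g_j$ by its square, as in \S\ref{ss:degenerate}. Let $\mu$ be a diffuse $\Gamma$-invariant probability measure on $V(\R)$.

\begin{proposition}\label{prop:noanalytic}
The measure $\mu$ gives no mass to real analytic submanifolds of $U(\R)$ of positive codimension.
\end{proposition}

\begin{proof}
Let $M\subset U(\R)$ be a connected real analytic submanifold of positive measure and of minimal dimension. We must show that $\dim M=\dim V$. A proper analytic subset of $M$ is a countable union of submanifolds of smaller dimension, so it has measure zero. As $\mu$ is diffuse, $M$ is Zariski dense in $V$. We may replace $M$ by an arbitrarily small connected open subset of positive measure, contained in any prescribed dense Zariski open set.

Let $m=\dim V+1$. By (b) and Lemma \ref{lem:neumann}, there exist $\theta_1,\ldots,\theta_m\in\tG$ such that the sum $\sum_i\theta_iS$ is direct. Let $\gamma_i\in\Gamma$ correspond to $\theta_i$, and set $g_{ij}=\gamma_i^{-1}g_j\gamma_i$. Pull back the abelian schemes and the sections of these twists to a common open subset of $V$, and call them $(A_{ij},s_{ij})$. Let
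\[
(A_i,s_i)=\prod_{j=1}^k(A_{ij},s_{ij}),\qquad (A,s)=\prod_{i=1}^m(A_i,s_i).
\]
By \eqref{eq:conj} we have $\langle s_i\rangle=\theta_iS$. Lemma \ref{lem:basic} shows that $A^\circ=\prod_iA_i^\circ$, and that $A_i^\circ$ surjects onto each $A_{ij}^\circ$.

By Lemma \ref{lem:degenerate}(1), each twist $g_{ij}$ satisfies one of two alternatives. Either it is non-degenerate at almost every point of $M$, or one of the countably many relations in that lemma holds identically on $M$. Suppose that for every $i$ the second alternative holds for some $j$. We obtain period forms $\ell_1,\ldots,\ell_m$ on $\Lie A$, where $\ell_i$ factors through $\Lie A_i$ and is non-zero on $\Lie A_i^\circ$. These forms are linearly independent on $\Lie A^\circ$. The functions $\ell_i(\lambda)$ are constant on $M$, hence on a small complexification of $M$. This complexification is Zariski dense in $V_\CC$, so Proposition \ref{prop:as} gives $m\leq\dim V$, a contradiction.

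Hence there is an index $i$ such that all the twists $g_{i1},\ldots,g_{ik}$ are non-degenerate almost everywhere on $M$. Let $\xi$ be a vector field of one of them, with flow $\phi_t$. We claim that $\xi$ is tangent to $M$. If not, the tangency locus is a proper analytic subset of $M$. There is then an open subset $M'\subset M$ of positive measure such that the sets $\phi_t(M')$, for small $t$, are pairwise disjoint. By Lemma \ref{lem:degenerate}(2), each of them has measure at least $\mu(M')$. This is impossible, as $\mu$ is finite.

The iterated brackets of the vector fields of $g_{i1},\ldots,g_{ik}$ are therefore tangent to $M$ as well. By (a), transported by $\gamma_i$, all these fields span the tangent space on a dense Zariski open set. This set meets $M$, hence $\dim M=\dim V$.
\end{proof}

\subsubsection{End of the proof}
Proposition \ref{prop:as}, applied with $m=1$ and $M$ open, shows that none of the relations of Lemma \ref{lem:degenerate}(1) holds on an open set. By Proposition \ref{prop:noanalytic}, each $g_j$ is thus non-degenerate almost everywhere. By Lemma \ref{lem:degenerate}(2), the Lie derivative of $\mu$ along the vector fields of $g_1,\ldots,g_k$ vanishes in the sense of distributions. The same is then true for their iterated brackets.

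In a chart of $U(\R)$, write $\mu=\rho\,dx$, where $\rho$ is a distribution. For the above fields $\xi$ we have $\xi\rho=-\rho\operatorname{div}\xi$. As they span the tangent space, we obtain
\[
d\rho=\rho\,\alpha
\]
for a real analytic one-form $\alpha$ that does not depend on $\mu$. This system is elliptic, so $\rho$ is smooth. Integrating along segments, we see that $\rho$ is real analytic, that it is determined by its value at one point, and that it vanishes either nowhere or everywhere in a connected chart. This proves Theorem \ref{thm:criterion}. \qed

\subsection{Strongly primitive groups}
Let $V$ be defined over $\R$ or $\CC$. Assume that $\Gamma$ is strongly primitive, contains a twist, and is not of Kummer type. We verify the conditions of \S\ref{sss:conditions}.

\begin{lemma}\label{lem:a}
There exist twists $g_1,\ldots,g_k\in\Gamma$ satisfying \textup{(a)}.
\end{lemma}

\begin{proof}
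The vector fields of all twists in $\Gamma$ generate a non-zero $\Gamma$-invariant foliation $\mathcal F$ of $V_\CC$. Choose finitely many twists whose vector fields and iterated brackets span $\mathcal F$ at every point of a dense open set $U$, on which $\mathcal F$ is regular.

For $x\in U(\CC)$, let $C_r(x)$ be the set of points reached from $x$ in $r$ steps, each step joining two points of $U(\CC)$ in the same orbit of one of the groups $A_j^\circ$. This set is constructible. The intersection of an orbit with $U(\CC)$ is connected, so $C_r(x)$ lies in the leaf of $x$. By the Chow--Rashevskii theorem, it contains an open subset of this leaf for large $r$. Therefore the Zariski closure of each leaf has dimension $\operatorname{rk}\mathcal F$.

A foliation with algebraic leaves is tangent to the fibres of a rational map \cite{GM89}. Thus the rational first integrals of $\mathcal F$ form a $\Gamma$-stable subfield of $K$ of transcendence degree $\dim V-\operatorname{rk}\mathcal F$. Its algebraic closure is $\tG$-stable and different from $\Ka$, hence it equals $\CC$. So $\operatorname{rk}\mathcal F=\dim V$.
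\end{proof}

\begin{lemma}\label{lem:b}
Let $g_1,\ldots,g_k\in\Gamma$ be twists. If $T\subset\cS(\Ka)$ is a finite-dimensional subspace stable under a large subgroup $\Delta\subset\tG$, then $T\cap\sum_j\langle g_j\rangle=0$.
\end{lemma}

\begin{proof}
Otherwise $T_E\neq0$ for a simple factor $E$ of the abelian variety of some $g_j$. The group $\Delta$ permutes the finitely many isogeny classes occurring in $T$, and $E$ is defined over a finite extension of $K$. Passing to a large subgroup, we may assume that $\Delta$ fixes the class of $E$. Then it stabilizes the field $L_E$. This field lies in the algebraic closure of the function field of the base of $g_j$, so it is not $\Ka$. By strong primitivity $L_E=\CC$.

We may therefore take $E$ to be a complex abelian variety, and $\Delta$ acts $D_E$-linearly on $T_E$. The kernel of the action of $\Delta\cap\Gal(\Ka/K)$ on $T_E$ is open, and it is normal in $\Delta$. Its fixed field $K_1$ is a cover. Let $e\in E(\Ka)$ represent a non-zero element of $T_E$. The sum of the conjugates of $e$ over $K_1$ is congruent to a positive multiple of $e$ modulo constant points. It is thus a non-constant point of $E(K_1)$.

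Let $V_1$ be a smooth projective model of $K_1$. We have shown that its Albanese map is not constant. The function field of the Albanese image is stable under $\Delta$, so by strong primitivity the Albanese map is generically finite. In particular $V_1$ has non-negative Kodaira dimension. The Iitaka fibration is invariant too, so the Kodaira dimension is $0$ or $\dim V_1$. The second value is excluded, because $\Bir(V_1)$ is infinite. By Kawamata's theorem \cite{Kaw81}, a smooth projective variety of Kodaira dimension zero with generically finite Albanese map is birational to an abelian variety. Hence $\Gamma$ is of Kummer type, a contradiction.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:real}}
The twists given by Lemma \ref{lem:a} satisfy (b) by Lemma \ref{lem:b}, so Theorem \ref{thm:criterion} applies. \qed

\section{Invariant measures on complex varieties}\label{sec:complex}

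In this section we prove Theorem \ref{thm:complex} and its corollaries.

\subsection{Reduction to a real subvariety}\label{ss:reduction}
Let $X$, $\Gamma$ and $\mu$ be as in Theorem \ref{thm:complex}. Let $V=\Res_{\CC/\R}X$, and let $X'$ be the complex conjugate of $X$, so that $V_\CC=X\times X'$. We use a prime for the conjugate of any object attached to $X$, and we write $K=\CC(X)$ and $K'=\CC(X')$.

\subsubsection{The real Zariski closure}
Let $W\subset V$ be an irreducible real subvariety of minimal dimension with $\mu(W(\R))>0$. The restriction of $\mu$ to $W(\R)$ is diffuse on $W$. In particular $W(\R)$ is Zariski dense in $W$, so $W$ is geometrically irreducible.

As $\mu$ is diffuse on $X$, the variety $W_\CC$ dominates $X$. By conjugation it dominates $X'$. Therefore every element of $\Gamma$ is a local isomorphism at the generic point of $W$. The translates of $W$ have the same mass, and two distinct translates meet in a null set. Hence there are finitely many of them, say $W_1,\ldots,W_r$. By ergodicity they carry $\mu$. The stabilizer $\Gamma_W$ of $W$ has finite index in $\Gamma$.

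\subsubsection{The two subfields}\label{sss:subfields}
Let $\Omega$ be an algebraic closure of $\CC(W)$, and let $\Ka$ and $\Kb$ be the algebraic closures of $K$ and $K'$ in $\Omega$. The group $\tG_W$ of lifts of $\Gamma_W$ to $\Omega$ preserves both of them. Its image in $\tG$ is large, because $\Gal(\Omega/\CC(W))$ has open image in $\Gal(\Ka/K)$. By strong primitivity, the field
\[
L=\Ka\cap\Kb
\]
is equal to $\Ka$ or to $\CC$.

\subsubsection{Restriction of twists}\label{sss:restriction}
Let $g\in\Gamma$ be a twist with data $(\pi,A,s)$. On $V$, it acts as the translation by the section $(s,s')$ of $\Res_{\CC/\R}A$. Consider the fibre of this abelian scheme at the generic point of the image of $W$. Replacing $g$ by a power, we may assume that $g\in\Gamma_W$, and that the Zariski closure $A_W$ of the multiples of $(s,s')$ in this fibre is connected.

The group $A_W$ preserves the corresponding fibre of $W$, since $(s,s')$ does. Therefore $g$ induces a twist of $W$. Its subspace is $\langle s\rangle+\langle s'\rangle\subset\cS(\Omega)$, and by Lemma \ref{lem:basic}(1) we have $A_W^\circ=(A\times A')^\circ$ over $\Omega$.

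\subsection{Proof of Theorem \ref{thm:complex}}
We treat the two values of $L$ separately.

\subsubsection{The case $L=\Ka$}
The fields $\Ka$ and $\Kb$ have the same transcendence degree, so they coincide. As $K$ and $K'$ generate $\CC(W)$, we get $\Omega=\Ka$ and $\dim W=n$. The group $\tG_W$ is a large subgroup of $\tG$, and $\CC(W)$ is a cover. Hence $\Gamma_W\subset\Bir(W)$ is strongly primitive and not of Kummer type. It contains a twist by \S\ref{sss:restriction}. Theorem \ref{thm:real}, applied to $W$ and to its translates, gives assertion (2).

\subsubsection{The case $L=\CC$}
By Lemma \ref{lem:basic}(3) we have
\begin{equation}\label{eq:direct}
\cS(\Ka)\cap\cS(\Kb)=0 .
\end{equation}
By Lemma \ref{lem:a}, there are twists $g_1,\ldots,g_k$ of $X$ satisfying (a) on a dense open set $U\subset X$. We replace them by powers as in \S\ref{sss:restriction}. By \eqref{eq:direct} and Lemma \ref{lem:basic}(2), we have
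\[
(A_j\times A_j')^\circ=A_j^\circ\times A_j'^{\,\circ}.
\]
Therefore, for every vector field $\xi$ of $g_j$, the fields $(\xi,0)$ and $(0,\xi')$ are tangent to $W_\CC$. These fields and their iterated brackets span the tangent space at every point of $U\times U'$, which meets $W_\CC$. It follows that $W=V$. It also follows that $g_1,\ldots,g_k$, seen as twists of $V$, satisfy (a) on $\Res_{\CC/\R}U$.

Let us check (b). Write $S=\sum_j\langle s_j\rangle$ and $S'=\sum_j\langle s_j'\rangle$. Let $T\subset\cS(\Omega)$ be a finite-dimensional $\tG_W$-stable subspace, and suppose that $v+v'\in T$ with $v\in S$ and $v'\in S'$. The subspace
\[
T_1=\bigl(T+\cS(\Kb)\bigr)\cap\cS(\Ka)
\]
contains $v$. It is finite-dimensional by \eqref{eq:direct}, and it is stable under a large subgroup of $\tG$. Lemma \ref{lem:b} gives $v=0$. The same argument on $X'$ gives $v'=0$.

Theorem \ref{thm:criterion} now shows that $\mu$ has a positive real analytic density on the connected manifold $U(\CC)$. Two measures as in (1) have the same null sets, so by ergodicity they are equal. This proves assertion (1) and completes the proof. \qed

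\subsection{Proof of Corollary \ref{cor:cy}}
Let $K_1$ be a cover, and let $X_1\to X$ be the normalization of $X$ in $K_1$. The elements of $\Gamma$ are isomorphisms in codimension one, so the branch divisor is preserved by a subgroup of finite index. Its class in $N^1(X)$ must vanish, hence the divisor is empty. By purity of the branch locus the map $X_1\to X$ is \'etale. As $X$ is simply connected, $K_1=K$. In particular $\Gamma$ is not of Kummer type.

Suppose that a large subgroup $\Delta$ stabilizes an algebraically closed field $L$ with $\CC\subsetneq L\subsetneq\Ka$. The fixed field of $\Delta\cap\Gal(\Ka/K)$ is a cover, so $\Delta$ contains $\Gal(\Ka/K)$. Hence $L$ is algebraic over $L\cap K$. The latter field defines a rational fibration of $X$, preserved by a subgroup of finite index of $\Gamma$. Its saturated relative tangent sheaf $\mathcal F\subset T_X$ has rank strictly between $0$ and $\dim X$. The class $c_1(\mathcal F)$ has a finite orbit, so it vanishes. This contradicts the slope stability of $T_X$, which holds because $X$ has a Ricci-flat K\"ahler metric with irreducible holonomy. Therefore $\Gamma$ is strongly primitive.

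Theorem \ref{thm:complex} thus applies. The canonical volume is invariant under $\Bir(X)$, and a measure as in (1) has the same null sets. By ergodicity, such a measure is the normalized canonical volume. In case (2) the field $\CC(W_i)$ is a cover, so it equals $K$. \qed

\subsection{Proof of Corollary \ref{cor:wehler}}

\subsubsection{The action on divisor classes}
We recall a computation from \cite{CO15}. By the Lefschetz theorem, $X$ is a simply connected Calabi--Yau manifold, and $N^1(X)$ has a basis $h_0,\ldots,h_n$ coming from the factors $\PP^1_\CC$. Since the projections contract no divisor, we have $\iota_i^*h_j=h_j$ for $j\neq i$, and
\[
\iota_i^*h_i=h_i+w_i,\qquad w_i=-2h_i+2\sum_{j\neq i}h_j .
\]
For $i\neq j$, the classes $w_i$ and $w_j$ are linearly independent, and we have $\iota_i^*w_i=-w_i$ and $\iota_i^*w_j=w_j+2w_i$. It follows that $(\iota_i\iota_j)^*$ is unipotent of infinite order.

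The map $\iota_i\iota_j$ acts by translation on the genus one fibres of the projection forgetting the coordinates $x_i$ and $x_j$. Its iterates have unbounded degree, so it is a twist. A class $v=\sum_la_lh_l$ with finite orbit is fixed by the unipotent maps $(\iota_i\iota_j)^*$. This gives $a_iw_i=a_jw_j$ for all $i\neq j$, hence $v=0$. Corollary \ref{cor:cy} therefore applies.

\subsubsection{The real form}
Assume that $\mu$ is not a multiple of $|\eta|^2$, and let $W$ be as in \S\ref{ss:reduction}. We have $\CC(W)=K$. Let $\sigma$ be the conjugation of $K$ over $\R(W)$. It commutes with a positive power of each $\iota_i\iota_j$, so it preserves the field of invariants of this power, namely $\CC(x_l: l\neq i,j)$.

Fix $l$ and $i\neq l$. The coordinates other than $x_i$ are algebraically independent. Intersecting the above fields over all $j\neq i,l$, we see that $\sigma$ preserves $\CC(x_l)$. Its fixed field in $\CC(x_l)$ is the function field of a real conic dominated by $W$. This conic has real points, because $W(\R)$ is Zariski dense in $W$. After a change of coordinate on each factor, we may thus assume that $x_l\in\R(W)$ for every $l$.

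The equation of $X$ is then real up to a scalar, and $W$ is birational over $\R$ to the real hypersurface it defines. The involutions $\iota_i$ are real, so $\mu$ is carried by $X(\R)$. By Theorem \ref{thm:real}, the ratio of $\mu$ to $|\eta|$ is constant on each connected component of $U(\R)$, for a dense open subset $U$. This ratio is invariant, so by ergodicity it takes a single non-zero value. \qed

\end{document}
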